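# Sharp noise sensitivity of Brownian last passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the environment of Brownian last passage percolation evolve for time $t\le 1$ under Ornstein–Uhlenbeck dynamics, and put $\tau=tn^{1/3}$. We prove that, as $\tau\to\infty$, the correlation between the two passage times across distance $n$ is $\tau^{-1+o(1)}$, and the expected overlap of the two geodesics is $n\tau^{-2+o(1)}$, uniformly in $n$. In particular the passage time decorrelates if and only if $t\gg n^{-1/3}$, as conjectured by Ganguly and Hammond. It follows that Bhatia's dynamics on the directed landscape becomes independent of its initial state at large times.

## 1. Introduction

An *environment* $\omega=(\omega_k)_{k\in\mathbb Z}$ consists of independent two-sided standard Brownian motions, called *lines*. We measure horizontal positions relative to the diagonal. Thus a *path* from $(x,i)$ to $(y,j)$ is a sequence $\pi_i=x,\dots,\pi_j=y$ with $\pi_k+k$ nondecreasing. On line $k\in(i,j]$ it covers the segment $[\pi_{k-1}+k-1,\pi_k+k]$. Its weight is the sum of the increments of the $\omega_k$ over these segments.

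Let $T(x,i;y,j)$ be the maximal weight, and call maximizing paths *geodesics*. Let $T_n=T(0,0;0,n)$, with geodesic $\gamma$. By Brownian scaling, the convention that uses $n+1$ lines is equivalent for our purposes.

The Ornstein–Uhlenbeck perturbation is $\omega^t=e^{-t}\omega+\sqrt{1-e^{-2t}}\,\tilde\omega$, where $\tilde\omega$ is an independent environment. Define
$$\rho_n(t)=\operatorname{Corr}\big(T_n(\omega),T_n(\omega^t)\big),\qquad O_n(t)=\mathbb E\,|\gamma(\omega)\cap\gamma(\omega^t)|,\qquad \tau=tn^{1/3},$$
where $|\cdot|$ is the total length of the shared segments.

### Previous results

- Ganguly and Hammond [GH24], building on Chatterjee [Ch], identified $n^{-1/3}$ as the scale at which the *geodesic* becomes chaotic. Their analysis gives $O_n(t)\le Cn/\tau$ and $\rho_n(t)\ge1-C\tau$. They conjectured that the *passage time* decorrelates when $\tau\to\infty$. This does not follow from the overlap bound, since the covariance is an integral of the overlap and $1/\tau$ is not integrable.
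- Ahlberg, Hillairet and Toropova [AHT] gave the first proof of noise sensitivity for a KPZ growth model. They showed that geometric last passage times decorrelate for noise $t\gg1/\log n$. To my knowledge this is the best known range.
- The directed landscape is a black noise [HP, GGH]. This is a qualitative statement about the static scaling limit.
- Bhatia [Bh1] proved that the overlap is nearly full for small fixed $\tau$, and constructed nontrivial subsequential limit dynamics $(\mathcal L^\tau)_{\tau\in\mathbb R}$ on the directed landscape. His open question (4) asks whether $\mathcal L^0$ and $\mathcal L^\tau$ become independent as $\tau\to\infty$.

### New results

**Theorem 1.** There is an absolute constant $C$ such that, whenever $t\le1$ and $\tau=tn^{1/3}\ge C$,
$$(\log\tau)^{-C}\le\tau\,\rho_n(t)\le e^{C\sqrt{\log\tau}\,\log\log\tau},\qquad
(\log\tau)^{-C}\le\tau^2\,\frac{O_n(t)}{n}\le e^{C\sqrt{\log\tau}\,\log\log\tau}.$$

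**Corollary 2.**

(a) As $n\to\infty$, $\rho_n(t_n)\to0$ if and only if $t_nn^{1/3}\to\infty$.

(b) For $k\ge1$, the fraction of $\operatorname{Var}T_n$ carried by Wiener chaoses of order at most $k$ is $(kn^{-1/3})^{1+o(1)}$ as $kn^{-1/3}\to0$.

(c) If $t_nn^{1/3}\to\infty$, the rescaled passage time fields of $\omega$ and $\omega^{t_n}$ converge to two independent directed landscapes.

(d) For each limit dynamics in [Bh1], $(\mathcal L^0,\mathcal L^\tau)$ converges in law to two independent directed landscapes as $\tau\to\infty$. The correlation of $\mathcal L^0(0,0;0,1)$ and $\mathcal L^\tau(0,0;0,1)$ is $\tau^{-1+o(1)}$.

### Method

We use a transversal fluctuation lemma of Baslingker, Basu, Bhattacharjee and Krishnapur [BBBK]. Local transversal fluctuation bounds confine geodesics to parallelograms, so passage times can be analysed through the independent noise in disjoint parallelograms. They use this to decorrelate different endpoints in one environment. Disjoint parallelograms also appear in Proposition 8, a step in decorrelating one endpoint in two environments.

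The overall strategy is inspired by the work of Garban, Pete and Schramm on percolation [GPS]. We prove two facts about the Fourier spectrum of $T_n$ in a slab of $\ell$ lines, both valid *whatever noise is applied outside the slab*. Given that the spectrum meets the slab:

1. it has a fair chance of having size about $\ell^{1/3}$ there;
2. it lies in only one of $K$ sub-slabs with probability at most about $K^{-1/3}$.

These facts compare the spectrum with a branching process.

Throughout, $c$ and $C$ are positive absolute constants that may change from line to line.

## 2. Known inputs

Put $L(x,i;y,j)=T(x,i;y,j)-2(j-i)-(y-x)$. The law of $L$ is invariant under translations and under the half-turn of the plane, which exchanges the endpoints. Geodesics between fixed endpoints are almost surely unique, and they are ordered as their endpoints are (see [DOV, SS]).

**(I1) One-point estimates** [Bar, LR]. For all $r,A\ge1$,
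$$\mathbb P\big(|L(0,0;0,r)|\ge Ar^{1/3}\big)\le Ce^{-cA},$$
and $r^{-1/3}L(0,0;0,r)$ converges to the Tracy–Widom law. Hence $\sigma^2:=\operatorname{Var}T_n\asymp n^{2/3}$. By Brownian scaling, a passage time across $k$ lines with horizontal length $w$ has mean at most $C\sqrt{kw}$.

**(I2) Transversal fluctuations** ([BBBK, Lemma 2.4]; the first part is [GH23, Corollary 1.5]). Let $\pi$ be the geodesic from $(x,i)$ to $(y,j)$, where $|y-x|\le(j-i)/2$. Let $\bar\pi$ be the linear interpolation of its endpoints. For $1\le A\le r^{1/20}$, each of the following has probability at most $Ce^{-cA}$:

- $\max_k|\pi_k-\bar\pi_k|\ge Ar^{2/3}$, where $r=j-i$;
- $|\pi_k-\bar\pi_k|\ge Ar^{2/3}$, where $r\le j-i$ and $k=i+r$ or $k=j-r$.

The cited statements concern vertical deviations. They imply these by Brownian scaling and monotonicity of paths.

**(I3) Busemann functions** [ARS, SS, BSS]. For fixed $|\mu|\le1/10$ let $x_N=(1-(1+\mu)^{-2})N$ and $y_N=((1-\mu)^{-2}-1)N$. Almost surely the limits
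$$h^\mu(y)=\lim_{N\to\infty}\big[L(x_N,-N;y,0)-L(x_N,-N;0,0)\big],$$
$$g^\mu(y)=\lim_{N\to\infty}\big[L(y,0;y_N,N)-L(0,0;y_N,N)\big]$$
exist for all $y$. The families $(h^\mu)$ and $(g^\mu)$ are independent and have the same law, the stationary horizon. This law has stationary increments and is invariant under $(h^\mu(\cdot))_\mu\mapsto(h^{-\mu}(-\,\cdot))_\mu$.

For $\mu<\nu$, both $h^\mu$ and $h^\nu$ are Brownian motions, with drifts $\mu$ and $\nu$. The pair can be represented as
$$h^\mu=Y,\qquad h^\nu=Y'+Q-Q(0),\qquad Q(x)=\sup_{y\le x}X(y)-X(x),\qquad X=Y'-Y,$$
where $Y,Y'$ are independent Brownian motions with drifts $\mu,\nu$. Thus $h^\nu-h^\mu$ is nondecreasing, and
$$h^\nu-h^\mu\text{ is constant on }[p,p']\text{ whenever }Q(p)>\operatorname{osc}_{[p,p']}X.\tag{1}$$

By the Brownian Burke theorem [OY, Theorem 2], $Q(p)$ is exponential with rate $\nu-\mu$, and the following are independent: $Q(p)$, the increments of $h^\nu$ to the left of $p$, and the increments of $h^\mu$ to the right of $p$.

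**(I4) Gaussian facts.** A passage time with horizontal length $w$ is a $\sqrt w$-Lipschitz function of the white noise. Its Malliavin gradient is the indicator of its geodesic. For a $\lambda$-Lipschitz function $F$, the Maurey–Pisier rotation argument [Pi], used for passage times in [Bh2], gives
$$\mathbb P\big(|F(\omega^s)-F(\omega)|\ge y\big)\le2e^{-y^2/(4s\lambda^2)}.\tag{2}$$
If $Z$ is a Brownian motion of variance $2$, started at $0$, with drift at most $2\mu$ in absolute value, then
$$\mathbb P\Big(\sup_{[0,d]}Z\le b\Big)\le Cb(\mu+d^{-1/2}).\tag{3}$$
We also use Gaussian tail bounds for Brownian oscillations without further comment.

## 3. Comparison and stability

The first lemma is a version of the Cator–Pimentel comparison [CP].

**Lemma 3.** Let $r$ be large and $1\le A\le r^{1/20}$. Put $\mu=5Ar^{-1/3}$ and $\Delta=[-2Ar^{2/3},2Ar^{2/3}]$. With probability at least $1-Ce^{-cA}$, the following hold for every $x\in\Delta$:

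1. On $\Delta$, the increments of $L(x,-r;\cdot,0)$ lie between those of $h^{-\mu}$ and $h^\mu$.
2. On $\Delta$, the increments of $L(\cdot,0;x,r)$ lie between those of $g^{-\mu}$ and $g^\mu$.
3. $|L(x,-r;y,0)|\le CA^2r^{1/3}$ for all $y\in\Delta$.

*Proof.* We have $x_N\ge\mu N$. By (I2), with probability at least $1-Ce^{-cA}$, the geodesic from $(x_N,-N)$ to $(\min\Delta,0)$ is to the right of $\Delta$ at level $-r$. By Fatou's lemma, with at least this probability it is so for infinitely many $N$.

For such $N$ and $y<y'$ in $\Delta$, a geodesic from $(x_N,-N)$ to $(y,0)$ crosses a geodesic from $(x,-r)$ to $(y',0)$. Exchanging their final portions gives
$$L(x,-r;y',0)-L(x,-r;y,0)\le L(x_N,-N;y',0)-L(x_N,-N;y,0).$$
Letting $N\to\infty$ gives one of the four comparisons. The others are proved in the same way.

For part 3, move $y$ to $0$ using part 1, move $x$ to $0$ using part 2 at level $-r$, and apply (I1). The Brownian motions involved are bounded by $CA^2r^{1/3}$ on $\Delta$ with the required probability. ∎

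The next lemma plays near-ties against the stability of local passage times, as in [GH24, Bh1]. Let $Z=h^0+g^0$, and let $Z'$ be the same function computed in $\omega^s$. Each is a Brownian motion of variance $2$.

**Lemma 4.** Let $x_*$ and $x_*'$ be the maximizers of $Z$ and $Z'$ on $[0,w]$. Then
$$\mathbb P(|x_*-x_*'|>1)\le C(s\sqrt w)^{1/50}.$$

*Proof.* We may assume that $A=(s\sqrt w)^{-1/25}$ is large. For each $j\ge0$ with $v:=2^{-j}w\ge1$, put $a=2^{j/100}A$. Summing over $j$, it suffices to prove
$$\mathbb P(v/2<|x_*-x'_*|\le v)\le Ca^{-1/2}.$$
Let $r=\lceil a^{20}v^{3/2}\rceil$ and $\mu=5ar^{-1/3}$. Then
$$w/v\le a^{100},\qquad \mu\sqrt v\le a^{-5},\qquad sr\le2a^{-5}v.$$
We show that each of the following three events fails with probability at most $Ca^{-1/2}$.

*(a) No near-tie: $Z(y)<Z(x_*)-\sqrt v/a$ for all $y\in[0,w]$ with $|y-x_*|\ge v/2$.*

Given $x_*$, the two processes $(Z(x_*)-Z(x_*\pm\cdot))/\sqrt2$ are Brownian meanders [De]. A meander of duration $d$ has density $\sqrt{\pi d/2}/R(d)$ with respect to the three-dimensional Bessel process $R$ [Im]. The $L^2$ norm of this density is a finite constant. Also
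$$\mathbb P\Big(\inf_{y\ge v/2}R(y)\le\sqrt v/a\Big)\le\mathbb E\frac{\sqrt v/a}{R(v/2)}\le C/a.$$
Cauchy–Schwarz gives the claim.

*(b) The functions $h^\mu-h^{-\mu}$ and $g^\mu-g^{-\mu}$ are constant on $[x_*-v,x_*+v]$, and the same holds in $\omega^s$ around $x_*'$.*

By the symmetries in (I3), it suffices to treat $h^\mu-h^0$. Use the representation in (I3) with $Y=h^0$, and put $b=\sqrt{av}$. Outside an event of probability $Ca^{100}e^{-ca}$, both $Z$ and $X$ oscillate by at most $b$ on $[p-v,p+2v]$ for every $p\in v\mathbb Z\cap[0,w)$. In that case, if $x_*\in[p,p+v]$ and constancy fails, then (1) and the maximality of $x_*$ give
$$Q(p-v)\le b,\qquad Z-Z(p-v)\le b\ \text{ on }[0,p-v],\qquad Z-Z(p+v)\le b\ \text{ on }[p+v,w].$$

The third event is independent of the first two. Given $Y'$ and $g^0$, the first is increasing and the second is decreasing in the path $Y(\cdot)-Y(p-v)$ to the left of $p-v$. The first does not involve $g^0$, and the second does not involve $Y'$. By the Harris inequality, the probability of all three is at most the product of their probabilities. By (3), the sum over $p$ is at most
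$$C\mu b\sum_{i=0}^{w/v-1}\frac{a}{\sqrt{(i+1)(w/v-i)}}\le C\mu ba\le Ca^{-3}.$$

*(c) Local stability.* For $p\in v\mathbb Z\cap[0,w]$ put $Z_p(y)=L(p,-r;y,0)+L(y,0;p,r)$, and let $Z_p'$ be its analogue in $\omega^s$. We require that:

- Lemma 3, with parameters $r,a$ and centred at each $p$, holds in both environments;
- $|Z_p(y)-Z_p'(y)|\le\sqrt v/(10a)$ for each $p$ and each $y\in a^{-4}v\mathbb Z$ with $|y-p|\le2v$;
- $Z$ and $Z'$ oscillate by at most $\sqrt v/(10a)$ on every subinterval of $[0,w]$ of length $a^{-4}v$.

By Lemma 3, inequality (2) with $\lambda^2=2r$, and a union bound, this fails with probability at most $Ca^{104}e^{-ca}$.

Suppose that (a)–(c) hold and $v/2<|x_*-x'_*|\le v$. Choose $p$ within distance $2v$ of both maximizers. By (b) and Lemma 3, $Z-Z_p$ and $Z'-Z_p'$ are constant between the maximizers. Approximate the maximizers by mesh points lying between them. Then (c) gives
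$$[Z(x_*)-Z(x_*')]+[Z'(x_*')-Z'(x_*)]\le6\sqrt v/(10a).$$
The second bracket is nonnegative, so this contradicts (a). ∎

## 4. Geometry at intermediate scales

From now on $t\le1$ and $\tau$ is larger than a sufficiently large absolute constant. In particular $n\ge\tau^3$. Set
$$M=\lceil(\log\tau)^2\rceil,\qquad r_*=\lceil\max(n\tau^{-4},M^{100})\rceil,\qquad s(\ell)=M^{-1400}\ell^{-1/3}.$$
A quantity is *negligible* if it is at most $Ce^{-cM}$. It remains negligible after taking a square root or multiplying by a fixed power of $\tau$. Since $n/r_*\le\tau^4$, our union bounds cost powers of $\tau$ and not of $n$.

A *slab* is a set of lines $I=(i,j]\subset(0,n]$ with $|I|=j-i\ge r_*$. Its *cells* are the intervals $[q|I|^{2/3},(q+1)|I|^{2/3})$ for $q\in\mathbb Z$. The slab is *tame* if
$$|L(x,i;y,j)|\le M^3|I|^{1/3}\quad\text{whenever }|x|\le3Mn^{2/3}\text{ and }|y-x|\le M|I|^{2/3}.$$
A path $\pi$ is *regular* if, for all $k,k'$ in its domain,
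$$|\pi_k|\le Mn^{2/3},\qquad|\pi_k-\pi_{k'}|\le M\max(|k-k'|,r_*)^{2/3}.$$
Restrictions of regular geodesics are regular geodesics.

Let $l_k$ be the length of the segment of $\gamma$ on line $k$. Part 3 of the next lemma is a version of the absence of cliffs in [GH23, GH24].

**Lemma 5.** There is an absolute $\varepsilon>0$ such that, for each slab $I$ with $|I|=\ell$, the following hold outside an event of negligible probability.

1. $I$ is tame.
2. $\gamma$ is regular.
3. For every $S\subset I$ with $|S|\le\varepsilon\ell$, we have $\sum_{k\in I\setminus S}\min(l_k,1)\ge\varepsilon^2\ell$.

*Proof.* Part 1 follows from Lemma 3(3) with $A=M$ and a union bound.

For part 2, use (I2) with $A=M/100$. Take a grid of levels containing $0$ and $n$, with spacings in $[r_*,2r_*]$. On each grid level take the mesh $r_*^{2/3}\mathbb Z$. Outside a negligible event, $|\gamma_i|\le A(n-i)^{2/3}$ at every grid level $i$.

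After level $i$, the path $\gamma$ is trapped between the geodesics to $(0,n)$ from the two mesh points adjacent to $\gamma_i$. Their chords have slope at most $2A(n-i)^{-1/3}$. Applying the local bound in (I2) to all such mesh geodesics gives $|\gamma_j-\gamma_i|\le4A(j-i)^{2/3}$ for all grid levels $i<j$.

Between consecutive grid levels, $\gamma$ is trapped between geodesics joining mesh points. The global bound in (I2) keeps it within $10Ar_*^{2/3}$ of its position at the earlier level. These bounds imply regularity, and only $\tau^C$ events were used.

For part 3, assume parts 1 and 2. The portion of $\gamma$ in $I$ then has weight at least $\ell$ and horizontal length at most $2\ell$. Its segments lie in one of $\tau^C$ deterministic horizontal windows of length $3\ell$. Fix a window and a small $\delta>0$. Call a path across $I$ in this window *degenerate* if its length outside some set $S'$ of at most $\delta\ell$ lines is at most $\delta\ell$.

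For a degenerate path, record $S'$, the integer parts of the endpoints of its segments on $S'$, and the integer parts of its two ends. There are at most $e^{C\delta\log(1/\delta)\ell}$ records. Each record confines the path to rectangles on disjoint sets of lines. These are at most $\delta\ell$ single lines of total width at most $5\ell$, and blocks of total width at most $5\delta\ell$.

The best weight across a rectangle with $k$ lines and width $w$ has mean at most $C\sqrt{kw}$. Indeed, extending a path to the corners costs two Brownian oscillations, and then (I1) applies. By Cauchy–Schwarz, the sum of these best weights has mean at most $C\sqrt\delta\,\ell\le\ell/2$. It is $\sqrt{10\ell}$-Lipschitz, so it reaches $\ell$ with probability at most $e^{-\ell/80}$. For small $\delta$, a union bound shows that $\gamma$ is degenerate in $I$ with negligible probability.

Finally take $\varepsilon=\delta/2$ and $S'=S\cup\{k\in I:l_k>4/\delta\}$. Then $|S'|\le\delta\ell$, so $\sum_{I\setminus S'}\min(l_k,1)\ge(\delta/4)\delta\ell=\varepsilon^2\ell$. ∎

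The next two lemmas use two-sided persistence of Busemann functions, an idea from [BBS]. The first says that all geodesics crossing a box in the perturbed environment pass near a short list of points computed from the unperturbed one.

**Lemma 6.** Let $r\ge M^{100}$, $s\le s(r)$ and $\Delta_0=[-M^2r^{2/3},M^2r^{2/3}]$. Let $\Pi(\omega)$ be the set of $y\in\Delta_0$ such that some geodesic $\pi$ from $\Delta_0\times\{-r\}$ to $\Delta_0\times\{r\}$ has $\pi_0=y$. There is a set $\Xi$ of at most $M^{27}$ points, determined by the lines $(-r,r]$ of $\omega$, such that
$$\mathbb P\big(\Pi(\omega^s)\not\subset\Xi+[-1,1]\big)\le C/M.$$

*Proof.* Cover $\Delta_0$ by at most $3M^{26}$ intervals $[p,p+w]$, where $w=M^{-24}r^{2/3}$. We first show that, with probability at least $1-C/M$, every point of $\Pi(\omega)$ maximizes $Z$ on its interval.

Apply Lemma 3 with $A=M^2$. Put $Z^\pm=h^{\pm\mu}+g^{\pm\mu}$ and $b=M\sqrt w$, so that $\mu b=5M^{-9}$. Represent the pairs $(h^{-\mu},h^\mu)$ and $(g^{-\mu},g^\mu)$ as in (I3). Outside a negligible event, $Z^\pm$ and the two processes $X$ oscillate by at most $b$ on each interval.

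A point $y\in\Pi\cap[p,p+w]$ maximizes some function $F=L(x,-r;\cdot,0)+L(\cdot,0;x',r)$ with $x,x'\in\Delta_0$. On $\Delta$, the increments of both $F$ and $Z$ lie between those of $Z^-$ and $Z^+$. Hence
$$\begin{aligned}Z^+-Z^+(p)&\le b&&\text{on }[p-r^{2/3},p],\\ Z^--Z^-(p+w)&\le b&&\text{on }[p+w,p+w+r^{2/3}].\end{aligned}\tag{4}$$

If $y$ does not maximize $Z$ on $[p,p+w]$, then $Z^+-Z^-$ is not constant there. By (1), one of the two variables $Q(p)$ is then at most $b$. By Burke's theorem, this event and the two events in (4) are independent. Each has probability at most $C\mu b$, using (3). The sum over intervals is at most $CM^{26}M^{-27}$, as claimed.

Now let $\Xi$ be the set of maximizers of $Z$ on the intervals. Apply the claim to $\omega^s$, and apply Lemma 4 on each interval. The inclusion fails with probability at most $C/M+CM^{26}M^{-28}$.

This $\Xi$ also uses lines of $\omega$ outside $(-r,r]$. Those lines are independent of the lines $(-r,r]$ of $(\omega,\omega^s)$. By Fubini's theorem we may freeze them at a deterministic value without increasing the failure probability. ∎

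**Lemma 7.** Let $J=(k,k+r]$ be a slab, let $B$ be one of its cells, and let $r\le d\le n$. Condition on a tame environment on $J$. The probability that some regular geodesic $\pi$ from level $k-d$ to level $k+r+d$ has $\pi_k\in B$ is at most $M^9(r/d)^{2/3}$.

*Proof.* We may assume $r/d\le M^{-10}$. Let $p$ be the left endpoint of $B$, and put $w=2Mr^{2/3}$. Apply Lemma 3 with parameters $d,M$, centred at $p$. Use part 1 at level $k$ and part 2 at level $k+r$. The corresponding functions $h^{\pm\mu}$ and $g^{\pm\mu}$ are independent of the environment on $J$. Outside a negligible event, each oscillates by at most $M^3r^{1/3}$ on $[p-w,p+w]$.

Suppose that $\pi$ exists. Then $\pi_k,\pi_{k+r}\in[p-w,p+w]$, and its endpoints are within $2Md^{2/3}$ of $p$. Put
$$F_1=L(\pi_{k-d},k-d;\cdot,k),\qquad F_2=L(\cdot,k+r;\pi_{k+r+d},k+r+d).$$
Compare $\pi$ with the best path through $(z,k)$ and $(z,k+r)$. Tameness gives
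$$F_1(z)+F_2(z)\le F_1(\pi_k)+F_2(\pi_{k+r})+2M^3r^{1/3}\qquad\text{for }|z-p|\le w+d^{2/3}.$$

Put $Z^\pm=h^{\pm\mu}+g^{\pm\mu}$ and $b=4M^3r^{1/3}$. It follows that $Z^+-Z^+(p-w)\le b$ for a distance $d^{2/3}$ to the left of $p-w$. Likewise $Z^--Z^-(p+w)\le b$ for that distance to the right of $p+w$. These events are independent by Burke's theorem. By (3), each has probability at most $CM^4(r/d)^{1/3}$. The negligible error is absorbed because $r/d\ge\tau^{-4}$. ∎

## 5. The spectrum in one slab

Write $T_n-\mathbb ET_n=\sum_mT_{n,m}$. Here $m=(m_1,\dots,m_n)\ne0$, and $T_{n,m}$ has Wiener chaos degree $m_k$ in line $k$. Let $\widehat{\mathbb E}$ be expectation under the probability measure giving $m$ mass $\|T_{n,m}\|_2^2/\sigma^2$. Put $m(I)=\sum_{k\in I}m_k$ and $|m|=\sum_km_k$.

We allow a different amount of noise on each line. Given $u\in[0,\infty]^n$, take independent environments $\xi,\tilde\xi$ and set
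$$\omega_k=e^{-u_k/2}\xi_k+\sqrt{1-e^{-u_k}}\,\tilde\xi_k.$$
In this section $\gamma$ is the geodesic in $\omega$. With the convention $\infty\cdot0=0$,
$$G:=\mathbb E[T_n(\omega)\mid\xi]=\mathbb ET_n+\sum_me^{-u\cdot m/2}\,T_{n,m}(\xi).$$

Let $q(x,k)$ be the conditional probability, given $\xi$, that $\gamma$ covers the point $x$ of line $k$. By (I4), the gradient of $G$ is $e^{-u_k/2}q(x,k)$. For a slab $I=(i,i+\ell]$ we therefore have
$$V_I(u):=\sigma^2\,\widehat{\mathbb E}[e^{-u\cdot m};\,m(I)>0]=\mathbb E\operatorname{Var}(G\mid\xi_{I^c}),$$
$$D_I(u):=\sigma^2\,\widehat{\mathbb E}[m(I)e^{-u\cdot m}]=\sum_{k\in I}e^{-u_k}\,\mathbb E\int q(x,k)^2\,dx.$$
Taking $u\equiv t$ gives the usual identities [Ch, GH24]
$$\rho_n(t)=\widehat{\mathbb E}e^{-t|m|},\qquad e^{-t}O_n(t)=\sigma^2\,\widehat{\mathbb E}\big[|m|e^{-t|m|}\big].\tag{5}$$

We compare $V_I$ and $D_I$ with the collision probability
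$$\Lambda_I(u)=\mathbb E\sum_B\lambda_B^2,\qquad\lambda_B=\mathbb P(\gamma_i\in B\mid\xi),$$
where $B$ runs over the cells of $I$. Call a cell *relevant* if it meets $[-2Mn^{2/3},2Mn^{2/3}]$. There are at most $CM(n/\ell)^{2/3}$ relevant cells, and $\gamma_i$ lies in one of them with probability at least $1/2$. By Cauchy–Schwarz,
$$\Lambda_I(u)\ge cM^{-1}(\ell/n)^{2/3}\ge\tau^{-3}.\tag{6}$$
So negligible errors can be absorbed into $\Lambda_I(u)$, uniformly in $u$.

Let $B^+$ be the union of the cells within distance $3M\ell^{2/3}$ of $B$, and put $\lambda_{B^+}=\mathbb P(\gamma_i\in B^+\mid\xi)$. Then
$$\mathbb E\sum_B\lambda_{B^+}^2\le CM^2\Lambda_I(u).\tag{7}$$

**Proposition 8.** For every $u$, we have $V_I(u)\le M^C\ell^{2/3}\Lambda_I(u)$.

*Proof.* With each relevant cell $B$ associate the parallelogram consisting of the intervals $B+k$ on the lines $k\in I$. These parallelograms are disjoint. The rest of $I$ forms one further block, which regular paths never meet.

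Let $\xi^B$ be $\xi$ with the white noise in block $B$ resampled. Define $\omega^B$ and $G^B$ from $\xi^B$, using the same $\tilde\xi$. By the Efron–Stein inequality,
$$V_I(u)\le\sum_B\mathbb E(G-G^B)_+^2.$$

Suppose that $\gamma$ is regular and that $I$ is tame in both $\omega$ and $\omega^B$. If $\gamma$ avoids the block, then $T_n(\omega)\le T_n(\omega^B)$. Otherwise $\gamma_i\in B^+$. In that case, replacing the portion of $\gamma$ in $I$ by an $\omega^B$-geodesic with the same endpoints shows that $T_n(\omega)-T_n(\omega^B)\le2M^3\ell^{1/3}$.

The complementary event has negligible probability. By (I1) and Cauchy–Schwarz, its contribution to $\mathbb E(T_n(\omega)-T_n(\omega^B))^2$ is a negligible multiple of $n^{2/3}$, hence of $\ell^{2/3}$. Taking conditional expectations given $(\xi,\xi^B)$ and summing over blocks gives
$$V_I(u)\le CM^6\ell^{2/3}\Big(\mathbb E\sum_B\lambda_{B^+}^2+\text{negligible}\Big).$$
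Now use (6) and (7). ∎

**Proposition 9.** Suppose that $\ell\ge Mr_*$ and that $u$ is constant on $I$, with value at most $2s(\ell)$. Then $D_I(u)\ge M^{-C}\ell\,\Lambda_I(u)$.

*Proof.* Let $r=\lfloor\ell/M\rfloor$. On $I$, the environment $\omega$ is a perturbation of $\xi$ by a time at most $s(\ell)\le s(r)$.

Fix a relevant cell $B$ with left endpoint $p$. For each level $k\in[i+r,i+\ell-r]$, apply Lemma 6 centred at $(p,k)$. This gives a $\xi$-measurable set $\Xi_{B,k}$. Call $k$ *bad for $B$* if the inclusion in that lemma fails.

Split the levels into residue classes modulo $2r$. Each class has at most $M$ members, which are bad independently, each with probability at most $C/M$. So a given class has more than $\varepsilon M/8$ bad members with probability at most $2^M(C/M)^{\varepsilon M/8}$, which is negligible. By Markov's inequality, outside a negligible event this happens for at most a fraction $\varepsilon/8$ of the classes. There are then at most $\varepsilon\ell/2$ bad levels.

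Let $\mathcal G$ be the event that this holds for every relevant $B$ and that the conclusions of Lemma 5 hold. Its complement has negligible probability.

Let $U_B$ be the union over $k$ of the sets $k+\Xi_{B,k}+[-1,2]$, placed on line $k+1$. It is $\xi$-measurable and has total length at most $3M^{27}\ell$.

On $\mathcal G\cap\{\gamma_i\in B\}$, the geodesic stays within $(M+1)\ell^{2/3}\le M^2r^{2/3}$ of $p$ throughout $I$. At each level $k\in[i+r,i+\ell-r]$ that is not bad, $\gamma_k$ is therefore within distance $1$ of $\Xi_{B,k}$. So $\gamma$ shares length at least $\min(l_{k+1},1)$ with $U_B$ on line $k+1$. At most $\varepsilon\ell/2+2r\le\varepsilon\ell$ lines are excluded, and Lemma 5(3) gives $|\gamma\cap U_B|\ge\varepsilon^2\ell$.

Let $q_B(x,k)$ be the conditional probability, given $\xi$, that $\mathcal G$ holds, $\gamma_i\in B$, and $\gamma$ covers $x$ on line $k$. Then $q\ge\sum_Bq_B$, so $q^2\ge\sum_Bq_B^2$. By Cauchy–Schwarz,
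$$\sum_{k\in I}\int q_B(x,k)^2\,dx\ge\frac{1}{3M^{27}\ell}\Big(\int_{U_B}q_B\Big)^2\ge cM^{-27}\ell\;\mathbb P(\mathcal G,\gamma_i\in B\mid\xi)^2.$$
Summing over $B$ and taking expectations gives $D_I(u)\ge cM^{-27}\ell\,(\Lambda_I(u)-2\mathbb P(\mathcal G^c))$. Now use (6). ∎

**Proposition 10.** Let $K$ be a power of two. Let $I$ be partitioned into $K$ slabs $J$ with $\ell/(2K)\le|J|\le2\ell/K$. Given any $u$, let $u^J$ equal $\infty$ on $I\setminus J$ and equal $u$ elsewhere. Then
$$\sum_J\Lambda_J(u^J)\le M^CK^{1/3}\Lambda_I(u).$$

*Proof.* Let $k_J$ be the initial level of $J$. For a cell $B'$ of $J$ put
$$\lambda_{J,B'}=\mathbb P(\gamma_{k_J}\in B'\mid\xi_{I^c},\xi_J).$$
If $B'_J$ denotes the cell of $J$ containing $\gamma_{k_J}$, then
$$\sum_J\Lambda_J(u^J)=\mathbb E\sum_{J,B'}\lambda_{J,B'}^2=\mathbb E\sum_J\lambda_{J,B'_J}.\tag{8}$$

Fix a relevant cell $B$ of $I$. Let $\alpha_{J,B}$ be the sum of $\lambda_{J,B'}$ over the cells $B'$ of $J$ within distance $M\ell^{2/3}$ of $B$. On those cells put $\nu_{J,B}(B')=\lambda_{J,B'}/\alpha_{J,B}$, with $0/0=0$. On all other cells put $\nu_{J,B}=0$.

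*Step 1: the total masses.* Let $\Phi_B=\lambda_{B^+}+\mathbb P(\gamma\text{ is not regular}\mid\xi)$. Then
$$\alpha_{J,B}\le\Phi_{J,B}:=\mathbb E[\Phi_B\mid\xi_{I^c},\xi_J].$$
Put $\bar\Phi_B=\mathbb E[\Phi_B\mid\xi_{I^c}]$. The variable $\bar\Phi_B$ and the variables $\Phi_{J,B}-\bar\Phi_B$ are projections of $\Phi_B$ onto mutually orthogonal subspaces. Hence
$$\mathbb E\max_J\alpha_{J,B}^2\le2\,\mathbb E\bar\Phi_B^2+2\sum_J\mathbb E(\Phi_{J,B}-\bar\Phi_B)^2\le2\,\mathbb E\Phi_B^2.$$
Summing over relevant $B$ and using (6) and (7),
$$\sum_B\mathbb E\max_J\alpha_{J,B}^2\le CM^2\Lambda_I(u).\tag{9}$$

*Step 2: a subadditive count.* For a union $H$ of $h$ consecutive slabs $J$, define
$$R_B(H)=\sum_{\substack{J\subset H\\ J\text{ tame}}}\ \sum_{B'}\nu_{J,B}(B')\,\mathbf 1\{\text{some regular geodesic }\pi\text{ across }H\text{ has }\pi_{k_J}\in B'\}.$$
Throughout this step, condition on $\xi_{I^c}$. Then $R_B(H)$ depends only on $(\xi_H,\omega_H)$, and $R_B(J)\le1$. If $H$ is split into consecutive parts $H_1,H_2$, then
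$$R_B(H)\le R_B(H_1)+R_B(H_2),$$
and the two terms on the right are independent.

To bound the mean of the term indexed by $J$, condition further on $(\xi_J,\omega_J)$. This fixes $\nu_{J,B}$ and leaves $\omega$ with its original law on $I\setminus J$. If $H$ has at least $j$ slabs on each side of $J$, Lemma 7 bounds that mean by $CM^9(j+1)^{-2/3}$. Therefore $\mathbb ER_B(H)\le CM^9h^{1/3}$.

We claim that, when $h$ is a power of two,
$$\mathbb E\,e^{Y}\le2,\qquad\text{where }Y=R_B(H)/(M^{10}h^{1/3}).$$
This is clear for $h=1$. If it holds for both halves of $H$, then $\mathbb Ee^{\theta Y}\le4$ with $\theta=2^{1/3}$. Also $\mathbb P(Y>1/2)\le C/M$ by the bound on the mean. Hölder's inequality gives
$$\mathbb Ee^Y\le e^{1/2}+4(C/M)^{1-1/\theta}\le2,$$
which proves the claim. In particular, $\mathbb P(R_B(I)>M^{11}K^{1/3})\le2e^{-M}$.

*Step 3: conclusion.* Outside a negligible event, $\gamma$ is regular, every $J$ is tame, and $R_B(I)\le M^{11}K^{1/3}$ for every relevant $B$. If in addition $\gamma_i\in B$, then
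$$\sum_J\lambda_{J,B_J'}\le R_B(I)\max_J\alpha_{J,B}\le M^{11}K^{1/3}\max_J\alpha_{J,B}.$$
The variables $\alpha_{J,B}$ are $\xi$-measurable, and $K\le\tau^4$. So, up to a negligible error, (8) is at most
$$M^{11}K^{1/3}\sum_B\mathbb E\big[\lambda_B\max_J\alpha_{J,B}\big].$$
Cauchy–Schwarz, (9) and (6) complete the proof. ∎

We now eliminate $\Lambda$. An *outside weight* for $I$ is a convex combination of functions $m\mapsto e^{-u\cdot m}$ with $u=0$ on $I$.

**Proposition 11.** There is an absolute constant $C_0$ with the following property. Let $|I|=\ell\ge Mr_*$, let $s\in[s(\ell)/2,s(\ell)]$, and let $W$ be an outside weight for $I$. Then
$$\widehat{\mathbb E}[We^{-2sm(I)};\,m(I)>0]\le(1-M^{-C_0})\,\widehat{\mathbb E}[We^{-sm(I)};\,m(I)>0].\tag{10}$$
If $I$ is partitioned as in Proposition 10, and $N(I)$ is the number of $J$ with $m(J)>0$, then
$$\widehat{\mathbb E}[We^{-2sm(I)};\,N(I)=1]\le M^{C_0}K^{-1/3}\,\widehat{\mathbb E}[We^{-sm(I)};\,m(I)>0].\tag{11}$$

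*Proof.* By linearity we may assume that $W$ is a single exponential. Put $\varphi(y)=\widehat{\mathbb E}[We^{-ym(I)};m(I)>0]$. Propositions 8 and 9 give $-\varphi'(y)\ge M^{-C}\ell^{1/3}\varphi(y)$ on $[s,2s]$. Integrating proves (10).

Next choose $u$ so that $e^{-u\cdot m}=We^{-2sm(I)}$. The left side of (11) equals $\sigma^{-2}\sum_JV_J(u^J)$. Applying Propositions 8, 10 and 9 in turn,
$$\sum_JV_J(u^J)\le M^C(\ell/K)^{2/3}K^{1/3}\Lambda_I(u)\le M^{C}K^{-1/3}\ell^{-1/3}D_I(u).$$
Since $ae^{-2sa}\le s^{-1}e^{-sa}\mathbf 1_{a>0}$, we have $D_I(u)\le\sigma^2s^{-1}\varphi(s)$. This proves (11). ∎

## 6. Proof of Theorem 1

### Upper bounds

Let $K$ be a power of two within a factor $2$ of $e^{\sqrt{\log\tau}}$. Let $j_*$ be the largest integer with $K^{j_*}\le\tau^3/M^{102}$. For $0\le j\le j_*$, the slabs of *generation $j$* are
$$\big(\lfloor qn/K^j\rfloor,\lfloor(q+1)n/K^j\rfloor\big],\qquad0\le q<K^j.$$
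These partitions are nested. Since $n\ge\tau^3$, every one of these slabs has at least $Mr_*$ lines.

Put $s_j=s(2n/K^j)$. This is an admissible value of $s$ in Proposition 11 for every slab of generation $j$. Moreover $s_{j+1}\ge2s_j$ and $2s_{j_*}\le t$.

Let $N_j$ be the number of generation-$j$ slabs $I$ with $m(I)>0$. For $x\in[0,1]$ define
$$\Gamma_j(x)=\widehat{\mathbb E}\big[x^{N_j}e^{-s_j|m|}\big],\qquad f(x)=x^2+\eta(x-x^2),\qquad\eta=M^{C_0}K^{-1/3}.$$
Note that $\eta\to0$ as $\tau\to\infty$. With $x_0=1-M^{-C_0}$, we claim that
$$\rho_n(t)\le\Gamma_{j_*}(x_0),\qquad\Gamma_{j+1}(x)\le\Gamma_j(f(x))\quad\text{for }j<j_*.\tag{12}$$

Both inequalities are proved by changing the factor belonging to one slab at a time. For any slab $J$,
$$x^{\mathbf 1\{m(J)>0\}}=x+(1-x)e^{-\infty\cdot m(J)}.$$
So at each step the product of the factors belonging to the other slabs is an outside weight.

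For the first inequality, start from $\rho_n(t)\le\widehat{\mathbb E}\prod_Ie^{-2s_{j_*}m(I)}$, with the product over generation $j_*$. By (10), replacing a factor by $x_0^{\mathbf 1\{m(I)>0\}}e^{-s_{j_*}m(I)}$ cannot decrease the expectation.

For the second, start from $\Gamma_{j+1}(x)\le\widehat{\mathbb E}\prod_Ix^{N(I)}e^{-2s_jm(I)}$, with the product over generation $j$. A factor equals $1$ if $m(I)=0$. Otherwise it is at most
$$x^2e^{-s_jm(I)}+(x-x^2)\,e^{-2s_jm(I)}\mathbf 1\{N(I)=1\}.$$
By (11), replacing the factor by $f(x)^{\mathbf 1\{m(I)>0\}}e^{-s_jm(I)}$ cannot decrease the expectation. This proves (12).

Since $N_0=1$, we have $\Gamma_0(x)\le x$. Hence $\rho_n(t)\le f^{\circ j_*}(x_0)$. The iteration has three phases.

- While $x\ge1/2$, we have $1-f(x)=(1-x)(1+x-\eta x)\ge\frac54(1-x)$. So the iterate is at most $1/2$ after $C\log M$ steps, and at most $1/4$ two steps later.
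- While $x\ge\eta$, we have $2f(x)\le(2x)^2$. So the iterate is at most $\eta$ after a further $C\log\log(1/\eta)\le C\log M$ steps.
- Once $x\le\eta$, we have $f(x)\le2\eta x$.

Therefore
$$\rho_n(t)\le(2\eta)^{j_*-C\log M}\le K^{-j_*/3}\,(2M^{C_0})^{j_*}\,K^{C\log M}.$$
We have $K^{j_*}\ge\tau^3/(M^{102}K)$, $j_*\le C\sqrt{\log\tau}$ and $\log M\le C\log\log\tau$. This gives the upper bound on $\rho_n(t)$.

For the overlap, (5) gives
$$O_n(t)\le C\sigma^2t^{-1}\rho_n(t/2)\le Cn\tau^{-1}\rho_n(t/2),$$
and the upper bound follows.

### Lower bounds

By (5), $\Psi(y):=e^{-y}O_n(y)$ is decreasing and $\sigma^2\rho_n(t)=\int_t^\infty\Psi$. Hence $O_n(t)\ge\Psi(2t)$ and $\sigma^2\rho_n(t)\ge t\Psi(2t)$. Both lower bounds therefore follow from
$$\Psi(2t)\ge M^{-C}n\tau^{-2}.\tag{13}$$

Let $\ell=\lfloor M^{-4200}t^{-3}\rfloor$. Suppose first that $\ell\ge Mr_*$. Then $t\le s(\ell)$. Apply Proposition 9 with $u\equiv2t$ to $\lfloor n/\ell\rfloor$ disjoint slabs, and use (6). This gives $\Psi(2t)\ge M^{-C}n(\ell/n)^{2/3}$, which implies (13).

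Suppose instead that $\ell<Mr_*$. Since $t^{-3}=n\tau^{-3}$, the definition of $r_*$ forces $t\ge M^{-C}$. Regular paths from $(0,0)$ to $(0,n)$ have length $n$ and lie in a deterministic set of total length at most $CMn^{5/3}$. By Jensen's inequality and Cauchy–Schwarz,
$$O_n(2t)\ge O_n(\infty)=\sum_k\int\mathbb P(\gamma\text{ covers }x\text{ on line }k)^2\,dx\ge cn^{1/3}/M.\tag{14}$$
Since $n\tau^{-2}=n^{1/3}t^{-2}\le M^Cn^{1/3}$, this again gives (13). ∎

## 7. Proof of Corollary 2

**(a)** This follows from Theorem 1, because $\rho_n$ is decreasing by (5).

**(b)** Put $\tau=n^{1/3}/k$. The fraction in question is $\widehat{\mathbb P}(|m|\le k)$, which is at most $e\rho_n(1/k)=\tau^{-1+o(1)}$.

If $k\ge3\log\tau$, it is at least $\rho_n(3k^{-1}\log\tau)-\tau^{-3}=\tau^{-1+o(1)}$. Otherwise $n^{1/3}\le3\tau\log\tau$, and the fraction is at least $\widehat{\mathbb P}(|m|=1)=O_n(\infty)/\sigma^2$. By (14), this is at least $\tau^{-1+o(1)}$.

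**(c) and (d)** Let $X_1,\dots,X_d$ be rescaled passage times whose rescaled endpoints converge to fixed points in the domain of the directed landscape. Their variances are bounded. By Brownian scaling, the correlation of $X_a(\omega)$ and $X_a(\omega^t)$ is $\rho_{n_a}(t)$, where $n_a\asymp n$ is the number of lines used.

Let $F$ and $G$ be bounded Lipschitz functions of $(X_1,\dots,X_d)$. The Gaussian covariance identity reads
$$\operatorname{Cov}(F(\omega),G(\omega^t))=\int_t^\infty e^{-y}\,\mathbb E\langle\nabla F(\omega),\nabla G(\omega^y)\rangle\,dy.$$
Each $\nabla X_a$ is nonnegative. So $|\nabla F|$ and $|\nabla G|$ are pointwise at most a constant times $\sum_a\nabla X_a$. Consequently
$$|\operatorname{Cov}(F(\omega),G(\omega^t))|\le C'\sum_{a,b}\operatorname{Cov}(X_a(\omega),X_b(\omega^t))\le C''\max_a\rho_{n_a}(t),$$
where $C'$ and $C''$ do not depend on $n$ or $t$. The last step is Cauchy–Schwarz for the positive semidefinite form $(X,X')\mapsto\operatorname{Cov}(X(\omega),X'(\omega^t))$.

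Each marginal field converges to the directed landscape [DOV], so the pairs are tight. Theorem 1 now gives (c).

For (d), take $t=\tau n^{-1/3}$ and let $n\to\infty$ along the subsequence defining the dynamics. Then let $\tau\to\infty$. The same bound gives asymptotic independence. The correlation estimates of Theorem 1 pass to the limit by the uniform integrability provided by (I1). ∎
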